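\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}
\title{Jacobians among the twists of\\ powers of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
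Let $A$ be an abelian variety over $\Qbar$ of sufficiently large dimension whose Sato--Tate group is the full unitary symplectic group. We prove that only finitely many curves over number fields of bounded degree, counted up to twist and in all genera together, have Jacobian $\Qbar$-isogenous to a power of $A$. Nothing is assumed about the degree or the field of definition of the isogeny. For every $A$ without factors of type IV, and in particular for every elliptic curve without complex multiplication, we show that such a Jacobian has a simple factor over the ground field whose dimension grows at least like a fixed power of the genus. The results are unconditional.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $J$ be an abelian variety over a number field $k$, and let $\ST(J)$ be its Sato--Tate group. The identity component $\ST(J)^0$ depends only on the $\Qbar$-isogeny class of $J$, while the component group reflects the way in which that class descends to $k$. The richest component groups come from twisting a power $A^n$ of a fixed abelian variety by an Artin representation. For abelian varieties this can be done for every $n$.

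Curves are less flexible. Fit\'e, Lorenzo Garc\'ia and Sutherland \cite{FLS} obtained $60$ Sato--Tate groups in dimension $3$ by twisting just two curves, the Fermat and Klein quartics, whose Jacobians are isogenous to cubes of elliptic curves. The classification for abelian threefolds \cite{FKS} uses twists of $A^n$ that need not come from curves, and its authors ask which groups occur for Jacobians. Behind this lies a question that makes sense in all genera at once. Call a curve $C$ of genus $g\geq2$ an \emph{$A$-curve} if $\Jac(C)_\Qbar$ is isogenous to an abelian subvariety of a power of~$A$. Does the following hold?
\smallskip

\begin{enumerate}
\item[(F)] For each $d$, the $A$-curves over number fields of degree at most $d$ are twists of finitely many curves.
\end{enumerate}
\smallskip

The main content of (F) is a bound on the genus. For elliptic curves $A$ it is an arithmetic form of a question of Ekedahl and Serre \cite{ES}. Kukulies \cite{Kuk} and Chen, Lu and Zuo \cite{CLZ} obtained such bounds when the elliptic factors and the isogeny are defined over the ground field, assuming the Sato--Tate conjecture in the non-CM case; see also \cite{Park}. Their method compares the Faltings height with the bad reduction forced by Frobenius eigenvalues of large multiplicity. Twisting can destroy these multiplicities, because the isogeny may be defined only over a field whose degree grows with $g$. In another direction, there are abelian varieties over $\Qbar$ that are isogenous to no Jacobian \cite{Tsi,MZ}, and abelian varieties with transcendental moduli none of whose powers is isogenous to a Jacobian \cite{dGS,dGSh}. These results produce suitable varieties $A$, whereas in (F) the variety is given in advance.
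\smallskip

\textbf{Main results.} Let $A_1,\dots,A_m$ represent the isogeny classes of simple factors of $A$. We say that $A$ is \emph{fully symplectic of rank at least $r$} if each $F_i=\End(A_i)\otimes\Q$ is a totally real field, each $r_i=\dim A_i/[F_i:\Q]$ is at least $r$, and
$$
\ST(A)^0\simeq\prod_i\USp(2r_i)^{[F_i:\Q]}.
$$
For simple $A$ the last condition is automatic when $r_1$ is odd \cite{BGK}. Thus every $A$ of odd dimension $r$ with $\End(A)=\Z$ is an example.

\begin{maintheorem}\label{thm: finite}
Let $A/\Qbar$ be fully symplectic of rank at least $r$, and let $d\geq1$. The following hold:
\begin{enumerate}
\item[{\rm(i)}] If $r\geq17$, then up to $\Qbar$-isomorphism only finitely many $A$-curves can be defined, together with their automorphisms, over a number field of degree at most $d$.
\item[{\rm(ii)}] If $r\geq10^6$, then {\rm(F)} holds for $A$.
\end{enumerate}
\end{maintheorem}

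The method does not prove (F) in small rank, and so does not settle the case of elliptic curves. There it shows that any counterexample must involve twists by very large irreducible representations.

\begin{maintheorem}\label{thm: factor}
Let $A/\Qbar$ be an abelian variety with no simple factor of type {\rm IV}. There is a constant $c>0$, depending only on $\dim A$, with the following property. If $C$ is an $A$-curve of genus $g$ over a number field $k$ of degree at most $d$, then $\Jac(C)$ has a $k$-simple factor of dimension $\gg_{A,d}g^c$.
\end{maintheorem}

In particular the genus is bounded when $\Jac(C)$ is $k$-isogenous to a power of a model of $A$, or to a product of twists of $A$. Neither the Sato--Tate nor the Mumford--Tate conjecture is assumed. Theorem~\ref{thm: factor} may be compared with Serre's theorem \cite{Ser97} that, over a fixed finite field, the dimension of the largest simple factor of a Jacobian tends to infinity with the genus.
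\smallskip

\textbf{Overview of the paper.} Buser and Sarnak \cite{BS} discovered that the period lattice of a Jacobian contains unusually short vectors, and Balacheff, Parlier and Sabourau \cite{BPS} showed that it contains many. In \S\ref{sec: periods} we combine this with Castelnuovo's inequality. The outcome is a bound on the genus, provided that short periods can be converted into homomorphisms $A\to\Jac(C)$ at a small cost.

The obstacle is that the period lattice may be very far from that of a power of $A$. The denominators involved come from many primes, each of which may affect a different part of the lattice. In \S\ref{sec: factors} we use the Galois action to move a given period, one prime at a time, into a part of the homology on which a single Galois element sees all the relevant denominators. Their product is then bounded by the order of an eigenvalue, and Theorem~\ref{thm: factor} follows.

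In \S\ref{sec: symplectic} we show that for symplectic groups of rank $r$, an eigenvalue of order $N$ forces the genus to be at least about $N^r$. This is the orbit argument used by Landazuri and Seitz \cite{LS} to bound the degrees of representations of finite groups of Lie type. For large $r$ it contradicts the bound of \S\ref{sec: periods}. The larger constant in part (ii) of Theorem~\ref{thm: finite}, which we have not tried to optimize, comes from controlling the Galois action on $\Aut(C_\Qbar)$.
\smallskip

\textbf{Notation.} Number fields lie in $\Qbar\subset\C$, and $G_k$ is the absolute Galois group of $k$. Curves are smooth, projective and geometrically connected. Homomorphisms of abelian varieties are taken over $\Qbar$. For a lattice $L$ we write $L_\Q$, $L_\R$, $L_p$ and $\widehat L$ for its tensor products with $\Q$, $\R$, $\Z_p$ and $\widehat\Z$. Euler's function is $\varphi$, the number of prime factors of $N$ is $\omega(N)$, and the Frattini subgroup of $P$ is $\Phi(P)$. Implied constants depend only on $A$, on $d$ and, where it appears, on $\varepsilon>0$.

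\section{Short periods and maps of small degree}\label{sec: periods}

\subsection{Twists}\label{sec: twists}
Fix a model of $A$ over a number field $k_0$ over which its endomorphisms are defined. Let $a=\dim A$ and $H=H_1(A(\C),\Z)$, and let $B$ be the commutant of $\End(A)$ in $\End_\Z(H)$. The semisimple algebra $B_\Q$ is spanned by the rational points of the Hodge group of $A$, and the Galois action on $\widehat H$ is a homomorphism $\varrho\colon G_{k_0}\to\widehat B^\times$.

Let $C$ be an $A$-curve of genus $g$ over $k$. For both theorems we may replace $k$ by $kk_0$, so from now on $k\supseteq k_0$ and $[k:k_0]\leq d$. Put
$$
J=\Jac(C),\qquad\Lambda=H_1(C(\C),\Z),\qquad V=\Lambda_\Q.
$$
Let $E$ be the intersection form on $\Lambda$, and let $\|\cdot\|$ be the Hodge norm, so that $\|x\|^2=|E(x,ix)|$. Evaluation gives an isomorphism
$$
V\simeq\Hom(A,J)_\Q\otimes_{\End(A)_\Q}H_\Q.
$$
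Thus $V$ is a $B_\Q$-module, and the $B$-linear maps $H\to V$ with image in $\Lambda$ are exactly the homomorphisms $A\to J$. The lattice $\Lambda$ need not be stable under $B$.

Every polarization is invariant under the Hodge group, so the polarizations of $A$ and $J$ induce the same involution $\dagger$ on $B_\Q$. The complex structure lies in $B_\R$, so the two Hodge norms also induce the same adjoint $b\mapsto b^*$. The eigenvalues of $b^*b$ on $V_\R$ are among those on $H_\R$. Hence
\begin{equation}\label{eq: norm}
\|bx\|\leq\|b\|\,\|x\|\qquad(b\in B,\ x\in V),
\end{equation}
where $\|b\|$ is the operator norm on $H_\R$, which does not depend on $C$.

The action of $G_k$ on $\Hom(A,J)$ defines a representation $\theta\colon G_k\to\Aut_B(V)$ with finite image. As in \cite[\S2]{FLS}, an element $\sigma\in G_k$ acts on $V\otimes\widehat\Z$ as $\theta(\sigma)\varrho(\sigma)$. In particular
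\begin{equation}\label{eq: stable}
\theta(\sigma)\varrho(\sigma)\widehat\Lambda=\widehat\Lambda.
\end{equation}
The element $\sigma$ multiplies $E$ by the cyclotomic character, and so does $\varrho(\sigma)$, because $\varrho(\sigma)^\dagger\varrho(\sigma)$ can be computed on $\widehat H$. Therefore $\theta(\sigma)$ preserves $E$, and it is an isometry for the Hodge norm.

\subsection{A bound for the genus}
The following is a case of \cite[Cor.~1.2]{BPS}.

\begin{theorem}[Balacheff--Parlier--Sabourau]\label{thm: BPS}
There is an absolute constant $c_1$ such that, for every compact Riemann surface of genus $g\geq2$, the lattice $\Lambda$ contains $\lfloor g/2\rfloor$ linearly independent vectors $x$ with $\|x\|^2\leq c_1\log g$.
\end{theorem}

\begin{lemma}\label{lem: map}
Fix a projective embedding of the dual variety $A^\vee$. There is a constant $c_2=c_2(A)$ with the following property. If $y\in V$ is nonzero and $By\subseteq\Lambda$, then there is a nonconstant map $f\colon C_\Qbar\to A^\vee$ of degree at most $c_2\|y\|^2$ such that, under Poincar\'e duality, $f^*H^1(A^\vee,\Z)\subseteq By$.
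\end{lemma}

\begin{proof}
Since $H_\Q$ is a faithful module over the semisimple algebra $B_\Q$, we can fix finitely many $B$-linear maps $\iota\colon H\to B$ whose images span $B_\Q$. For one of them, $v(h)=\iota(h)y$ is a nonzero homomorphism $A\to J$. Let $f$ be the composition of an Abel--Jacobi map with the dual of $v$. Under the identification $H^1(A^\vee,\Z)=H$ we have $f^*=\pm v$. The hyperplane class is a fixed element $\sum h_j\wedge h_j'$ of $\bigwedge^2H$, so the degree of $f$ is $|\sum E(vh_j,vh_j')|$. Now apply \eqref{eq: norm}.
\end{proof}

\begin{lemma}\label{lem: castelnuovo}
Suppose that $C_\Qbar$ has a nonconstant rational function of degree at most $T$. Let $\pi\colon C_\Qbar\to Y$ correspond to the subfield generated by all functions of degree at most $T^3$. Then $\deg\pi\leq T$ and $g(Y)\leq T^4$.
\end{lemma}

\begin{proof}
Start with a rational subfield of index at most $T$, and adjoin functions of degree at most $T^3$ one at a time. If a step $L\subset L'$ has degree $n$, then Castelnuovo's inequality \cite[Thm.~3.11.3]{Sti} gives $g(L')\leq ng(L)+(n-1)(T^3-1)$. Thus $g(L')+T^3\leq n(g(L)+T^3)$. The product of the degrees $n$ is at most $T$.
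\end{proof}

\begin{proposition}\label{prop: genus}
Let $R\geq1$. Suppose that for every nonzero $x\in\Lambda$ there is a nonzero $y\in\Z[\theta(G_k)]\,x$ with
$$
By\subseteq\Lambda\qquad\text{and}\qquad\|y\|\leq R\|x\|.
$$
Then $g\ll R^8(\log g)^4$.
\end{proposition}

\begin{proof}
Put $T=c_1c_2R^2\log g$. By Theorem~\ref{thm: BPS} and Lemma~\ref{lem: map}, there is a nonconstant function of degree at most $T$ on $C_\Qbar$. Let $\pi\colon C_\Qbar\to Y$ be as in Lemma~\ref{lem: castelnuovo}, with degree $\delta\leq T$. We have an orthogonal decomposition into $B_\Q$-modules
$$
V=\pi^*H_1(Y,\Q)\oplus W,\qquad W=\ker\pi_*.
$$
The function field of $Y$ is stable under $G_k$, so $W$ is the homology of an abelian subvariety defined over $k$. Hence $W$ is stable under $\theta(G_k)$.

Suppose that $\lfloor g/2\rfloor>2T^4$. Then some $x\in\Lambda$ with $\|x\|^2\leq c_1\log g$ lies outside $\pi^*H_1(Y,\Q)$. The vector $x'=\delta x-\pi^*\pi_*x\in\Lambda$ is $\delta$ times the projection of $x$ to $W$, so $x'\neq0$ and $\|x'\|\leq\delta\|x\|$. Apply the hypothesis to $x'$, and then Lemma~\ref{lem: map}. We obtain a nonconstant map $f\colon C_\Qbar\to A^\vee$ of degree at most $\delta^2T\leq T^3$ with $f^*H^1(A^\vee,\Z)\subseteq W$. The ratios of the coordinates of $f$ are functions on $Y$, so $f$ factors through $\pi$. The image of $f^*$ then lies in both summands of $V$, which is absurd. Thus $\lfloor g/2\rfloor\leq2T^4$.
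\end{proof}

\section{Simple factors over the ground field}\label{sec: factors}

In this section $A$ has no factor of type IV. A \emph{pro-$p$ element} of a profinite group is one that topologically generates a pro-$p$ group.

\begin{lemma}\label{lem: generators}
There are an integer $s$ depending only on $a$, a positive integer $c_0$, and elements $t^{(1)},\dots,t^{(s)}\in\widehat B^\times$ depending only on $A$ and $d$, such that the following hold:
\begin{enumerate}
\item[{\rm(a)}] Each $t=t^{(j)}$ lies in $\varrho(G_k)$ whenever $[k:k_0]\leq d$, and each component $t_p$ is a pro-$p$ element.
\item[{\rm(b)}] For each such $t$, every prime $p$ and every $n\geq0$, we have $c_0p^{2an}\Z_p[t_p]\subseteq\Z_p[t_p^{p^n}]$.
\item[{\rm(c)}] The $\widehat\Z$-span of the product $\widehat\Z[t^{(s)}]\cdots\widehat\Z[t^{(1)}]$ contains $c_0\widehat B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_1$ be a finite extension of $k_0$ such that the $p$-adic monodromy groups over $k_1$ are connected and $\varrho(G_{k_1})$ is the product of its projections $\varrho_p(G_{k_1})$; see \cite{Ser13}. We use two results valid for all sufficiently large $p$.

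First, the Zariski closure $\mathcal G$ of $\varrho_p(G_{k_1})$ over $\Z_p$ is reductive, and the Galois image modulo $p$ contains the subgroup $\mathcal G(\F_p)^+$ generated by the elements of order $p$ \cite{Win}. Second, if $k'/k_1$ has bounded degree, then $A[p]$ is a semisimple $G_{k'}$-module with commutant $\End(A)/p$ \cite{MW}. The image of $G_{k'}$ therefore spans $B/p$.

The Rosati involution is trivial on the centre of $\End(A)$. By Faltings' theorem, the connected centre of $\mathcal G$ thus consists of homotheties, and $\F_p^\times\mathcal G(\F_p)^+$ has bounded index in $\mathcal G(\F_p)$. It follows that $\mathcal G(\F_p)^+$ spans $B/p$ for large $p$. By Nakayama's lemma, outside a finite set $S$ of primes the algebra $B_p$ is generated by $4a^2$ pro-$p$ elements of $\varrho_p(G_{k_1})$. We include in $S$ all $p\leq\max(d,2a+1)$. For $p\in S$, Faltings' theorem gives $4a^2$ elements of $\varrho_p(G_{k_1})\cap(1+p^2B_p)$ that generate $B_p\otimes\Q_p$.

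Let $t_p$ be any of these generators. If $p\notin S$, put $\nu=t_p-1$. The Cayley--Hamilton theorem gives $\nu^{2a}\in p\Z_p[\nu]$, so the binomial theorem gives
$$
t_p^{p^n}-1=p^n\nu',\qquad\nu'\in\nu+\nu^2\Z_p[\nu].
$$
Since $\nu$ is nilpotent modulo $p$, we have $\Z_p[\nu']=\Z_p[\nu]$. This ring is spanned by the powers of $\nu'$ of exponent less than $2a$, which proves (b) at $p$. If $p\in S$, write $t_p=\exp(p^2\nu)$ with $\nu\in B_p$. Then $t_p^{p^n}-1=p^{n+2}\nu'$ with $\nu'\in\nu+p\Z_p[\nu]$, and (b) follows in the same way.

Now assemble the local generators into $4a^2$ elements of $\varrho(G_{k_1})$, and raise each to the power $d!$. The resulting elements satisfy (a), and the computation above applies to them as well. By that computation they still generate $B_p$ for $p\notin S$, and an open subring for $p\in S$. Repeating the list $4a^2$ times and enlarging $c_0$ gives (c).
\end{proof}

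Let $D$ be the largest dimension of a $k$-simple factor of $J$. The space $V$ is a sum of $\theta$-stable rational subspaces of dimension at most $2D$. If some $\theta(\sigma)$ has an eigenvalue of order $N$, then $\varphi(N)\leq2D$, and hence
\begin{equation}\label{eq: order}
N\leq8D^2.
\end{equation}
The order of $\theta(\sigma)$ itself may be far larger. The next lemma involves only the order of one eigenvalue.

\begin{lemma}\label{lem: round}
Let $t$ be one of the $t^{(j)}$. Let $x\in V$ be nonzero, and let $\mathcal M=\prod_p\mathcal M_p$ be a submodule of $\widehat B$ with $\mathcal Mx\subseteq\widehat\Lambda$. Then there is a nonzero $y\in\Z[\theta(G_k)]\,x$ with
$$
\widehat\Z[t]\,\mathcal My\subseteq\widehat\Lambda\qquad\text{and}\qquad\|y\|\leq c_0(8D^2)^{2a+1}\|x\|.
$$
\end{lemma}

\begin{proof}
Choose $\sigma\in G_k$ with $\varrho(\sigma)=t$, and let $\sigma_p$ be its $p$-part in the procyclic group that it generates. Then $\varrho(\sigma_p)$ has component $t_p$ at $p$ and component $1$ elsewhere. The elements $u_p=\theta(\sigma_p)$ commute, have $p$-power order, and are almost all trivial. By \eqref{eq: stable}, $u_p$ preserves $\Lambda_\ell$ for $\ell\neq p$, and $u_pt_p$ preserves $\Lambda_p$. So the largest $t_p$-stable sublattice $\Lambda_p'$ of $\Lambda_p$ is preserved by every $u_\ell$, including $u_p$.

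Start with $z=x$ and go through the primes in increasing order. At the prime $p$, let $n_p\geq0$ be minimal such that $u_p^{p^{n_p}}$ fixes the current vector $z$. If $n_p>0$, replace $z$ by the nonzero vector
$$
\bigl(u_p^{p^{n_p-1}}-1\bigr)z.
$$

When we reach $p$, the earlier operations have preserved the inclusion $\mathcal M_pz\subseteq\Lambda_p$. The element $\sigma_p^{p^{n_p}}$ acts on $B_pz$ as $t_p^{p^{n_p}}$, because $u_p$ commutes with $B$. Hence $\Z_p[t_p^{p^{n_p}}]\mathcal M_pz\subseteq\Lambda_p$, and Lemma~\ref{lem: generators}(b) gives
\begin{equation}\label{eq: persist}
c_0p^{2an_p}\mathcal M_pz\subseteq\Lambda_p'.
\end{equation}
This inclusion is preserved by the operation at $p$ and by all later ones.

Let $z$ now denote the final vector, and put $N=\prod_pp^{n_p}$. For each $p$, the vector $z$ lies in the sum of the eigenspaces of $u_p$ for eigenvalues of order exactly $p^{n_p}$. Thus $\theta(\sigma)=\prod_pu_p$ has an eigenvalue of order $N$, and \eqref{eq: order} applies. Since the $u_p$ are isometries, $\|z\|\leq2^{\omega(N)}\|x\|\leq N\|x\|$. By \eqref{eq: persist} we may take $y=c_0N^{2a}z$.
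\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: factor}]
Let $x\in\Lambda$ be nonzero. Starting with $\mathcal M=\widehat\Z$, apply Lemma~\ref{lem: round} to $t^{(1)},\dots,t^{(s)}$ in turn, each time replacing $\mathcal M$ by the span of $\widehat\Z[t^{(j)}]\mathcal M$. Multiply the last vector by $c_0$. By Lemma~\ref{lem: generators}(c), the hypothesis of Proposition~\ref{prop: genus} holds with $R\ll D^{2s(2a+1)}$. Therefore $g\ll D^{16s(2a+1)}(\log g)^4$.
\end{proof}

\section{Symplectic Sato--Tate groups of large rank}\label{sec: symplectic}

\subsection{Congruence subgroups}\label{sec: congruence}
From now on $A$ is fully symplectic of rank at least $r\geq17$. We may assume that its simple factors are pairwise nonisogenous. Let $\cO_i$ be the ring of integers of $F_i$. A polarization of $A_i$ is the trace of an $F_i$-bilinear alternating form $\psi_i$. After an isogeny we have $H=\bigoplus_i\cO_i^{2r_i}$, with the standard basis of each summand symplectic for $\psi_i$. Then $B=\prod_i\mathrm M_{2r_i}(\cO_i)$.

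Let $K(M)=\prod_pK_p(M)$ be the principal congruence subgroup of level $M$ in $\prod_i\Sp_{2r_i}(\widehat\cO_i)$. The Mumford--Tate group of $A$ is contained in the group of $\prod_iF_i$-linear symplectic similitudes with a common scalar multiplier. By hypothesis the $\ell$-adic monodromy group already fills this group, so the Mumford--Tate conjecture holds for $A$. The derived group is simply connected, and the multiplier is left inverse to the Hodge cocharacter, so the Hodge structure of $A$ is Hodge-maximal. Under these two conditions the adelic Galois image is open in the finite adelic points of the Mumford--Tate group, by a theorem of Cadoret and Moonen \cite{CM}.

The group $K(1)$ is topologically finitely generated, so it has finitely many open subgroups of each index. We can therefore fix a multiple $M_0$ of $120$ such that
\begin{equation}\label{eq: open}
K(M_0)\subseteq\varrho(G_k)\qquad\text{whenever }[k:k_0]\leq d.
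\end{equation}

Let $\cX\subset B$ be the finite set of square-zero endomorphisms $X\colon y\mapsto\beta\,\psi_i(h,y)h$. Here $\beta$ runs through a $\Z$-basis of $\cO_i$, and $h$ runs through the standard basis vectors of $\cO_i^{2r_i}$ and the sums of two distinct ones. These elements span the Lie ring $\bigoplus_i\mathfrak{sp}_{2r_i}(\cO_i)$, and their pairwise products span $B$. The elements $1+p^nX$ topologically generate $K_p(p^n)$, unless $p^n=2$. For $n\geq1$ this holds because they generate the Frattini quotient $K_p(p^n)/K_p(p^{n+1})$ of a uniform pro-$p$ group. For $n=0$ it holds because they generate two opposite Siegel unipotent subgroups.

To each $X\in\cX$ we attach some further elements. Extend $h=e_1$ to a symplectic basis of $\Z^{2r_i}$ whose first half is $e_1,\dots,e_{r_i}$. Identify a symmetric tensor $S$ in $e_1,\dots,e_{r_i}$, with coefficients in $\Z_p$, with an endomorphism by means of $\psi_i$, so that $X=\beta\,e_1\otimes e_1$. The elements $1+\beta S$ form a commutative group $U_{p,X}$, which we identify with the additive group of these tensors. It is normalized by the group $\mathrm{GL}_{r_i}(\Z_p)$ that preserves the two halves of the basis. Let $l(s)$ be the element of this group that fixes $e_1$ and sends $e_j$ to $e_j+s_je_1$ for $j\geq2$. It fixes $e_1\otimes e_1$ and acts by
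\begin{equation}\label{eq: levi}
e_1\otimes e_j+e_j\otimes e_1\ \longmapsto\ e_1\otimes e_j+e_j\otimes e_1+2s_j\,e_1\otimes e_1.
\end{equation}

\begin{lemma}\label{lem: level}
Let $m\geq0$, with $m\geq2$ if $p=2$. A continuous representation of $K_p(p^m)$ of dimension $\Delta\geq1$, over a discrete field of characteristic different from $p$, is trivial on $K_p(p^n)$ for
$$
n=2m+v_p(2)+\left\lfloor\frac{\log_p\Delta}{r-1}\right\rfloor.
$$
\end{lemma}

\begin{proof}
Over an algebraic closure, $p^mU_{p,X}$ acts through a sum of characters. Suppose that one of them takes a value of order $p^\nu$ at $1+p^mX$. By \eqref{eq: levi}, it has at least $p^{(\nu-m-v_p(2))(r-1)}$ conjugates under the $l(s)$ with $s_j\in p^m\Z_p$. This number is at most $\Delta$, so $m+\nu\leq n$. Hence every $1+p^nX$ acts trivially.
\end{proof}

\subsection{Central extensions}
Let $\Gamma_C$ be the image of $G_k$ under $(\theta,\varrho)$. If $(u,1)\in\Gamma_C$, then $u$ preserves $\Lambda$ and $E$, so it is an automorphism of the polarized Jacobian. By Torelli's theorem and the Hurwitz bound,
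\begin{equation}\label{eq: kernel}
\ker\bigl(\Gamma_C\to\varrho(G_k)\bigr)\subseteq\pm\Aut(C_\Qbar),\qquad\text{a group of order less than }168g.
\end{equation}

\begin{proposition}\label{prop: central}
Let $M$ be a multiple of $120$. Suppose that a closed subgroup $\Gamma$ of $\Gamma_C$ projects onto $K(M)$ with kernel central in $\Gamma$. Then the following hold:
\begin{enumerate}
\item[{\rm(i)}] $g\ll M^{65}g^{16/r+\varepsilon}$.
\item[{\rm(ii)}] There is a positive integer $M'$, depending only on $M$ and $g$, such that $M'B\Lambda\subseteq\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $M_1=8M^3$. We first lift each group $M_1U_{p,X}$ to $\Gamma$. Let $\lambda=1+M$ if $p\mid M$, and let $\lambda=2$ otherwise. Let $\tau\in K_p(M)$ be the scalar $\lambda$ in $\mathrm{GL}_{r_i}(\Z_p)$. It acts on $U=MU_{p,X}$ as multiplication by $\lambda^2$. Write a tilde for a lift to $\Gamma$.

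Since the kernel is central, the commutator $[\tilde x,\tilde y]$ is a bimultiplicative, $\tau$-invariant pairing on $U$. It is thus killed by $\lambda^4-1$, and the preimage of $(\lambda^4-1)U$ is commutative. On $(\lambda^4-1)U$, the map $x\mapsto[\tilde\tau,\tilde x]$ is then a homomorphism lifting multiplication by $\lambda^2-1$. The number $(\lambda^2-1)(\lambda^4-1)$ is $8M^2$ times a $p$-adic unit. We obtain a continuous homomorphic section
$$
\kappa_{p,X}\colon M_1U_{p,X}\longrightarrow\Gamma.
$$
By construction it is equivariant for all elements of $K(M)$ that normalize $U$ and commute with $\tau$. These include the $l(s)$ with $s_j\in M\Z_p$, and all of $K_\ell(M)$ for $\ell\neq p$. In particular, sections at different primes commute. Write
$$
\kappa_{p,X}(1+M_1X)=(u_{p,X},\,1+M_1X),
$$
where the second entry is placed at $p$. The isometry $u_{p,X}$ has $p$-power order, is trivial for almost all $p$, and preserves $\Lambda_\ell$ for $\ell\neq p$.

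Let $\Lambda^-$ be the largest $B$-stable sublattice of $\Lambda$. Since $\varrho(\sigma)\in\widehat B^\times$, it follows from \eqref{eq: stable} that $\theta(G_k)$ preserves $\Lambda^-$. We claim that
\begin{equation}\label{eq: claim}
z\in\Lambda_p,\quad u_{p,X}^{p^n}z=z\ \text{ for all }X\in\cX\qquad\Longrightarrow\qquad M_1^2p^{2n}z\in\Lambda_p^-.
\end{equation}
Indeed, $u_{p,X}^{p^n}$ fixes $B_pz$ pointwise, so by \eqref{eq: stable} each $p^nM_1X$ preserves $B_pz\cap\Lambda_p$. The claim follows because the pairwise products of elements of $\cX$ span $B$. An element of $\mathrm{GL}_{2g}(\Q)$ of prime power order has order at most $4g$, so \eqref{eq: claim} already proves (ii).

For (i), let $x\in\Lambda$ be nonzero. We proceed as in Lemma~\ref{lem: round}, starting with $z=x$. At the prime $p$, let $n_p\geq0$ be minimal such that all the $u_{p,X}^{p^{n_p}}$ fix the current vector $z$. If $n_p>0$, choose $X_p\in\cX$ for which
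$$
\bigl(u_{p,X_p}^{p^{n_p-1}}-1\bigr)z
$$
is nonzero, and replace $z$ by this vector. When we reach $p$ we still have $z\in\Lambda_p$. So $M_1^2p^{2n_p}z\in\Lambda_p^-$ by \eqref{eq: claim}, and this remains true afterwards. Let $z$ be the final vector, and put $N=\prod_pp^{n_p}$ and $y=M_1^2N^2z$. Then
\begin{equation}\label{eq: cost}
0\neq y\in\Z[\theta(G_k)]\,x,\qquad By\subseteq\Lambda,\qquad\|y\|\leq M_1^2N^22^{\omega(N)}\|x\|.
\end{equation}

It remains to bound $N$. By construction, $u=\prod_{p\mid N}u_{p,X_p}$ has an eigenvalue $\zeta$ of order $N$. Its eigenspace in $V\otimes\C$ contains an eigenvector for the commutative group $\prod_{p\mid N}M_1U_{p,X_p}$, acting through the sections $\kappa$ and the first projection of $\Gamma$. Apply to this eigenvector lifts of the elements $l(s)$, with $s_j\in M\Z_p$ chosen independently for each $p\mid N$. By \eqref{eq: levi} we obtain eigenvectors for at least $(N/2M)^{r-1}$ distinct characters, all in the $\zeta$-eigenspace of $u$. Since $u$ is rational, each conjugate of $\zeta$ has the same multiplicity. Thus
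$$
\varphi(N)\,(N/2M)^{r-1}\leq2g,
$$
and $N\ll Mg^{1/r+\varepsilon}$. By \eqref{eq: cost}, Proposition~\ref{prop: genus} applies with $R\ll M^{8+\varepsilon}g^{2/r+\varepsilon}$. This gives (i).
\end{proof}

\subsection{Automorphisms}
If the automorphisms of $C$ are not defined over $k$, the kernel \eqref{eq: kernel} need not be central. It can be made central at a level that is a small power of $g$.

\begin{proposition}\label{prop: aut}
If $r\geq10^6$, then the hypothesis of Proposition~\ref{prop: central} holds for some $M\ll g^{1/80}$.
\end{proposition}

\begin{proof}
By \eqref{eq: open} and \eqref{eq: kernel}, there is a minimal closed subgroup $\Gamma$ of $\Gamma_C$ that projects onto $K(M_0)$. The normalizer of a Sylow subgroup of its kernel also projects onto $K(M_0)$, by the Frattini argument. The kernel is therefore the product of its Sylow subgroups $P_q$. Consequently $\Gamma$ is the fibre product over $K(M_0)$ of extensions
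$$
1\longrightarrow P_q\longrightarrow\Gamma_q\longrightarrow K(M_0)\longrightarrow1.
$$
It suffices to find in each $\Gamma_q$ a central extension of a congruence subgroup containing $K(M)$. Fix $q$ with $P_q\neq1$, and write $P=P_q$ and $|P|=q^m$.

We first treat the primes $p\neq q$. The group $K(M_0)$ acts on $P/\Phi(P)$, which has dimension at most $\Delta=\log_2(168g)$. Let $M^\flat$ be the product over all $p$ of the prime powers given by Lemma~\ref{lem: level} for the groups $K_p(M_0)$ and this $\Delta$. Then
$$
M^\flat\ll\prod_{p^{r-1}\leq\Delta}\Delta^{1/(r-1)}\ll g^\varepsilon,
$$
and $K'=\prod_{p\neq q}K_p(M^\flat)$ acts trivially on $P/\Phi(P)$. The preimage of $K'$ therefore acts on $P$ through a $q$-group.

Let $\Gamma'$ be the closed subgroup of this preimage generated by its pro-$p$ elements for all $p\neq q$. It is normal in $\Gamma_q$ and centralizes $P$. It projects onto $K'$, since $K'$ is generated by such elements. If $\gamma$ lies in the preimage of $K_q(M_0)$, then $x\mapsto[\gamma,x]$ is a homomorphism from $\Gamma'$ to its central $q$-subgroup $\Gamma'\cap P$, and so it is trivial. Thus $\Gamma'$ is a central extension of $K'$ that commutes with the preimage of $K_q(M_0)$.

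We now shrink the latter preimage. Suppose that we have a closed subgroup which is an extension of $K_q(q^n)$ by a subgroup $Q$ of $P$, and that $w=\dim Q/\Phi(Q)$ is at least $2^{13}$. We raise $n$ in three steps.
\begin{enumerate}
\item[(1)] Raise $n$ by at most $2$, so that $K_q(q^n)$ is uniform.
\item[(2)] Raise $n$ by $\lceil\log_qw\rceil$. Since $K_q(q^{n+j})$ consists of $q^j$-th powers of elements of $K_q(q^n)$, the unipotent action on $Q/\Phi(Q)$ becomes trivial.
\item[(3)] Raise $n$ by $1$. The $\F_q$-cohomology of a uniform group is generated in degree one \cite[V.2.2.6--7]{Laz}, so its $H^2$ restricts to zero on the Frattini subgroup. The extension by $Q/\Phi(Q)$ now splits.
\end{enumerate}
We can thus replace $Q$ by $\Phi(Q)$, at the cost of raising $n$ by at most $4+\log_2w\leq17w/2^{13}$. Repeat this as long as possible. The values of $w$ sum to at most $m$, so we end with
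$$
n\leq v_q(M_0)+17m/2^{13}
$$
and with a kernel $Q$ generated by fewer than $2^{13}$ elements.

The centralizer of $Q$ now has index at most $q^{2^{13}m}$. Apply Lemma~\ref{lem: level} to the complex permutation representation on the cosets of its image in $K_q(q^n)$. It shows that this image contains $K_q(q^{n_q})$, where
$$
n_q\leq2v_q(M_0)+v_q(2)+\eta m,\qquad\eta=\frac{34}{2^{13}}+\frac{2^{13}}{r-1}<0.0124.
$$
The part of the centralizer that lies over $K_q(q^{n_q})$ is a central extension. Its product with $\Gamma'$ is a central extension of $K_q(q^{n_q})\times K'$.

We may therefore take $M=M^\flat\prod_qq^{n_q}$. By \eqref{eq: kernel} we have $M\ll g^{\eta+\varepsilon}\ll g^{1/80}$.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{thm: finite}]
Suppose first that the automorphisms of $C$ are defined over $k$. They commute with the Galois action on $\widehat\Lambda$ and with $B$, hence with $\theta(G_k)$. So the kernel \eqref{eq: kernel} is central, and by \eqref{eq: open} Proposition~\ref{prop: central} applies with $M=M_0$. For $r\geq17$, part (i) of that proposition bounds $g$.

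Part (ii) then gives a bounded integer $M'$ with $M'\Lambda\subseteq\Lambda^-\subseteq\Lambda$, where $\Lambda^-$ is the largest $B$-stable sublattice. By the Jordan--Zassenhaus theorem there are finitely many $B$-lattices of bounded rank up to isomorphism. The $B$-module structure determines the complex structure, so there are finitely many possibilities for $J_\C$. An abelian variety has finitely many principal polarizations up to isomorphism \cite{NN}, and Torelli's theorem now gives statement~(i).

If $r\geq10^6$, then Propositions~\ref{prop: central} and~\ref{prop: aut} give
$$
g\ll g^{65/80+16/r+\varepsilon}
$$
for every $A$-curve over $k$, so $g$ is again bounded. The automorphisms of $C$ are then defined over an extension of $k$ of bounded degree, and statement (ii) follows from (i).
\end{proof}

\end{document}
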